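\documentclass[10pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
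\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Density of orbits of fibrewise rigid rational self-maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Zariski dense orbit conjecture of Medvedev and Scanlon for every dominant rational self-map which preserves a rational affine connection. More generally, it is enough that the map preserve a tower of fibrations and a connection along the fibres of each step. This follows from a lifting theorem which is valid over an arbitrary base, and which applies in particular to all fibrewise regular maps of semiabelian fibrations. We also show that an arbitrary monoid of dominant affine self-maps of a connected algebraic group has either a Zariski dense orbit or a nonconstant invariant rational function.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field of characteristic $0$. By a \emph{system} $(X,\varphi)$ we mean an irreducible variety over $K$ with a dominant rational self-map. A point $x\in X(K)$ \emph{has a dense orbit} if $\varphi$ is defined at each of $x,\varphi(x),\varphi^2(x),\dots$ and the set $\OO_\varphi(x)$ of these points is Zariski dense. Given a dominant rational map $\pi\colon X\dra B$ with $\pi\circ\varphi=\psi\circ\pi$, we call $(X,\varphi)$ an \emph{extension} of $(B,\psi)$, and $(B,\psi)$ a \emph{factor} of $(X,\varphi)$.

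\begin{definition}
An extension $X\dra B$ is \emph{parallelized} if the space $\Omega_{K(X)/K(B)}$ of relative rational $1$-forms is spanned over $K(X)$ by $\varphi$-invariant forms. It is \emph{rigid} if there is an extension $P\dra X$ such that $P\dra B$ is parallelized.
\end{definition}

The main theorem of this paper concerns towers of such extensions.

\begin{theorem}\label{main}
Let $(X,\varphi)$ be a system admitting a tower of rigid extensions
$$X=X_n\dra X_{n-1}\dra\cdots\dra X_0=\Spec K.$$
Then either some $x\in X(K)$ has a dense orbit, or $f\circ\varphi=f$ for some nonconstant $f\in K(X)$.
\end{theorem}

An extension is rigid whenever $\varphi$ preserves a rational connection, not necessarily flat, on the tangent bundle of the generic fibre. Indeed, take for $P$ the bundle of frames of $T_{X/B}$; the components of the tautological form and of the connection form are invariant and give a basis of $\Omega_{K(P)/K(B)}$.

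Such a connection exists if the generic fibre is a torsor under a connected algebraic group $G$ over $K(B)$ and $\varphi$ is equivariant for a homomorphism $G\to\psi^*G$: declare the vector fields coming from $\Lie G$ to be horizontal. When $G$ is semiabelian, the equivariance only asks that $\varphi$ be regular on the generic fibre, and when $G$ is abelian it is automatic. For instance, Theorem~\ref{main} applies to all maps
$$(x_1,\dots,x_n)\longmapsto\bigl(h_1x_1^{M_1},\ h_2(x_1)x_2^{M_2},\ \dots,\ h_n(x_1,\dots,x_{n-1})x_n^{M_n}\bigr),$$
where $x_i\in\bG_m^{r_i}$, the $M_i$ are nonsingular integer matrices, and the $h_i$ are arbitrary rational maps to $\bG_m^{r_i}$. Since rigidity passes to intermediate factors, the theorem also covers affine maps of homogeneous spaces and Latt\`es maps.

Theorem~\ref{main} is a case of the Zariski dense orbit conjecture.

\begin{conjecture}[{\cite[Conjecture~7.14]{MS}}]\label{conj}
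Every system has either a $K$-point with dense orbit or a nonconstant invariant rational function.
\end{conjecture}

The conjecture grew out of a question of Zhang \cite{Zh}. It is a theorem of Amerik and Campana \cite{AC} when $K$ is uncountable, so the fields of interest are those like $\overline\Q$. For $K$ of finite transcendence degree over $\Q$, Xie \cite{Xie} introduced the adelic topology on $X(K)$ and proposed the stronger \emph{adelic conjecture}: if there is no nonconstant invariant function, then all points of some nonempty adelic open set have dense orbits. The earlier results closest to ours are these.
\begin{itemize}
\item Conjecture~\ref{conj} was proven for abelian varieties by Ghioca and Scanlon \cite{GSc}, and for regular self-maps of semiabelian varieties by Ghioca and Satriano \cite{GSa}. The adelic versions are due to Xie \cite{Xie} and to Jia, Shibata, Xie and Zhang \cite{JSXZ}.
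\item Ghioca and Hu \cite{GH} treated endomorphisms of commutative linear algebraic groups, and Kamensky and Moosa \cite{KM} treated isotrivial systems.
\item Ghioca and Xie \cite{GX} showed that the conjecture lifts from a system $(B,\psi)$ to skew-linear maps $(b,y)\mapsto(\psi(b),C(b)y)$.
\item The adelic conjecture holds for surjective endomorphisms of projective surfaces \cite{Xie,JXZ} and for a class of triangular maps of affine space \cite{JSXZ}.
\end{itemize}

We deduce Theorem~\ref{main} from the next statement. It makes no geometric assumption on the base, so it can be combined with any known case of the adelic conjecture.

\begin{theorem}\label{lifting}
Assume that $K$ has finite transcendence degree over $\Q$. If the adelic conjecture holds for $(B,\psi)$, then it holds for every rigid extension of $(B,\psi)$.
\end{theorem}

The theorem of \cite{GSa} corresponds to a single semiabelian fibre over a point. It can be extended in a second direction. Ghioca and Scanlon proved the analogue of Conjecture~\ref{conj} for finitely generated commutative monoids acting on abelian varieties, and asked whether any restriction on the monoid is needed \cite[Section~1]{GSc}. For semiabelian varieties even the finitely generated commutative case was left open in \cite[Remark~4.4]{GSa}. We settle both questions. A self-map of an algebraic group is \emph{affine} if it is a group endomorphism followed by a translation; every regular self-map of a semiabelian variety is affine.

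\begin{theorem}\label{monoid}
Let $G$ be a connected algebraic group over $K$, and let $S$ be any monoid of dominant affine self-maps of $G$. Then either $\OO_S(x)=\{s(x):s\in S\}$ is Zariski dense for some $x\in G(K)$, or some nonconstant $f\in K(G)$ is invariant under all of $S$.
\end{theorem}

The proofs in \cite{GSc,GSa} rest on the Mordell--Lang theorem, which is not available for Theorem~\ref{main} because the fibres carry no group law. Our substitute is Proposition~\ref{dichotomy}: the generic fibre of a parallelized extension carries either a finite-dimensional stable space of functions or a closed invariant $1$-form. To prove it we view the parallelism as a flat connection, as in \cite{BC}. We control its singularities by reduction modulo $p$, and its monodromy by a theorem of Cadorel, Deng and Yamanoi \cite{CDY}. Shafarevich maps were used in a similar spirit for endomorphisms of foliations in \cite{LPRT}, and the self-maps of $\bP^1$ preserving a structure of this kind were classified by Casale \cite{Cas}.

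Section~\ref{facts} collects the known results which we need. Section~\ref{useful} studies invariant subvarieties and invariant parallelisms. The three theorems are proven in Section~\ref{proofs}.

\section{Properties of systems, groups and connections}\label{facts}

\subsection{Notation}
Varieties are irreducible. A system, or an action of a monoid, \emph{has no invariants} if all its invariant rational functions lie in $K$. A \emph{coset} is a translate of a connected algebraic subgroup.

A \emph{cover} of $(X,\varphi)$ is a generically finite extension of $(X,\varphi^n)$ for some $n\ge1$. When passing to a cover, we replace the maps on all factors by the same iterate. If $B'$ is a cover of a factor $B$ of $X$, then one of the finitely many components of $X\times_BB'$ dominating $X$ is periodic. It is a cover of $X$ which dominates $B'$.

\subsection{Invariant functions and dense orbits}

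\begin{fact}\label{noinv}
Assume $(X,\varphi)$ has no invariants. If $\sigma$ extends $(\varphi^n)^*$, with $n\geq1$, to an algebraic extension of $K(X)$, then the fixed field of $\sigma$ is $K$. In particular, covers of $X$ have no invariants.
\end{fact}

\begin{proof}
The coefficients of the minimal polynomial over $K(X)$ of a fixed element are $\varphi^n$-invariant. If $f$ is $\varphi^n$-invariant, then the symmetric functions of $f,\dots,f\circ\varphi^{n-1}$ are constant, and so $f$ is constant.
\end{proof}

The next fact is implicit in \cite{BGR}.

\begin{fact}\label{graphs}
If a monoid $S$ of dominant rational self-maps of $X$ has no invariants, then the union of the graphs of its elements is dense in $X\times X$.
\end{fact}

\begin{proof}
Suppose that $\sum_{i=1}^na_i\,s^*b_i=0$ for all $s\in S$, where $a_i,b_i\in K(X)$ and the $b_i$ are linearly independent over $K$. Let $U\subset K(X)^n$ be the $K(X)$-span of the vectors $(s^*b_1,\dots,s^*b_n)$. It is stable under $S$, so its reduced row echelon basis is invariant and therefore lies in $K^n$. No nonzero linear form over $K$ vanishes at $(b_1,\dots,b_n)\in U$. Hence $U=K(X)^n$ and all $a_i$ are zero.
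\end{proof}

In the rest of this subsection $K$ has finite transcendence degree over $\Q$. A property holds for \emph{almost all} points if it holds on a nonempty adelic open set. A system is \emph{good} if almost all of its points have dense orbits.

\begin{fact}[{\cite[Section~3]{Xie}}]\label{adelic}
The adelic topology refines the Zariski topology, morphisms are continuous, flat morphisms are open, and any two nonempty open subsets of a variety meet. For every system $(X,\varphi)$ and every dense Zariski open $U\subset X$, there is $m\ge1$ such that, for almost all $x$, the orbit of $x$ is well defined and contained in $U$, and the closure of $\OO_{\varphi^m}(x)$ is irreducible.
\end{fact}

A point with dense orbit under $\varphi$ has a dense orbit under each $\varphi^n$. Together with Fact~\ref{adelic}, this shows that factors of good systems are good, and that a cover of $X$ is good if and only if $X$ is good.

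\begin{fact}[{\cite[Theorem~1.7]{JSXZ}}]\label{JSXZ}
A dominant regular self-map of a semiabelian variety is good if it has no invariants.
\end{fact}

\subsection{Semiabelian varieties}
Let $A$ be a semiabelian variety over $K$. Its dominant regular self-maps are translates of isogenies, and $\End(A)$ is a free $\Z$-module of finite rank (see \cite[Section~2]{GSa}). For an algebraically closed field $E\supset K$, every algebraic subgroup of $A_E$ is the closure of its torsion points, and so is defined over $K$.

\begin{fact}[{\cite[Section~5.6]{NW}, \cite[Theorems~11.6 and~11.12]{Iit}}]\label{ueno}
A closed subvariety of $A$ with finite stabilizer is of log general type, and hence has only finitely many dominant self-morphisms.
\end{fact}

\begin{fact}\label{free}
Given $y_1,\dots,y_m\in A(K)$, there is $x\in A(K)$ with the following property. If $\lambda\in\End(A)$, if $H\subset A$ is an algebraic subgroup, and if $\lambda(x)\in H+\sum_i\End(A)y_i$, then $\lambda(A)\subset H$.
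\end{fact}

\begin{proof}
Choose $k\ge1$ such that $y=k(y_1,\dots,y_m)$ generates a dense subgroup of a connected group $A'\subset A^m$. By \cite[Proposition~3.5]{GSa}, there is $x\in A(K)$ such that no proper algebraic subgroup of $A\times A'$ mapping onto $A'$ contains $(x,y)$. Thus $(x,y)$ generates a dense subgroup of $A\times A'$. The hypothesis on $\lambda$ gives $\mu\in\Hom(A',A)$ with $k\lambda(x)+\mu(y)\in H$. Therefore $\lambda(A)=k\lambda(A)\subset H$.
\end{proof}

\begin{fact}[{Faltings \cite[Chapter~VI]{FW}}]\label{faltings}
Let $k$ be a finitely generated field of characteristic $0$. Up to isomorphism, a $k$-isogeny class contains only finitely many abelian varieties over $k$ equipped with a polarization of given degree.
\end{fact}

\subsection{Flat connections}
Let $\nabla$ be a flat algebraic connection of rank $n$ on a smooth complex variety $V$. Spread it out over a finitely generated ring $R\subset\CC$. At a closed point $u\in\Spec R$ of characteristic $p$ we have the $p$-curvature $\Psi(\partial)=\nabla_\partial^p-\nabla_{\partial^p}$. It is $p$-linear in the vector field $\partial$, it is horizontal, and its values commute \cite[Section~5]{Katz}. Hence there is a unique $\chi_u\in\Sym(\Omega^1_{V_u})[T]$, homogeneous of degree $n$, such that
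$$\chi_u(\partial,T)^p=\det\bigl(T^p-\Psi(\partial)\bigr).$$
Its formation commutes with \'etale pullback. Over an algebraic closure of the function field we have $\chi_u=\prod_j(T-\eta_j)$ for certain $1$-forms $\eta_j$. Up to a Frobenius twist, their graphs make up the \emph{$p$-support} of $\nabla$. By a \emph{general} $u$ we mean any closed point of a suitable dense open subset of $\Spec R$.

We call $\nabla$ \emph{nonsingular} along a prime divisor of a smooth model of $V$ if it has no pole there after a rational change of basis.

\begin{fact}\label{connections}
\begin{enumerate}
\item[(a)] For general $u$ the $p$-support is Lagrangian \cite[Theorem~2.2.1]{Bit}. In particular, each $\eta_j$ which is a rational form on the geometric fibre over $u$ is closed.
\item[(b)] If $\chi_u=T^n$ for general $u$, then $\nabla$ has regular singularities \cite[Theorem~13.0]{Katz}.
\item[(c)] Assume $\nabla$ has regular singularities. Then it is nonsingular along a divisor exactly when its local monodromy there is trivial. If its monodromy group is finite, then its horizontal sections are algebraic \cite[Chapter~II]{De1}.
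\end{enumerate}
\end{fact}

A representation of $\pi_1(Y)$ is \emph{big} if it has infinite image on the normalization of every positive-dimensional subvariety through a very general point of $Y$.

\begin{fact}\label{CDY}
Let $N$ be a nontrivial connected semisimple complex group, and let $V$ and $Y$ denote smooth complex quasiprojective varieties.
\begin{enumerate}
\item[(a)] If $\rho\colon\pi_1(V)\to N$ has torsion-free image, then on a dense open set $\rho$ is the pullback of a big representation of some $\pi_1(Y)$ by a dominant rational map $V\dra Y$ with connected general fibres \cite[Section~4]{Kol}.
\item[(b)] If $\pi_1(Y)$ has a big representation with Zariski dense image in $N$, then $Y$ is of log general type \cite[Theorem~A]{CDY}.
\end{enumerate}
\end{fact}

The map in (a) is Koll\'ar's Shafarevich map for $\ker\rho$. The image of $\rho$ on its very general fibre is finite, hence trivial, so $\rho$ descends over an open set where the map is a fibre bundle.

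\section{Useful results}\label{useful}

\subsection{Invariant subvarieties of semiabelian varieties}
The idea of studying invariant subvarieties through Fact~\ref{ueno} goes back to work of Pink and Roessler; see \cite{PR}. We need a version in which the field of definition moves.

Let $A$ be a semiabelian variety over $K$, and let $E\supset K$ be algebraically closed of finite transcendence degree $e$ over $K$. A self-map of $A_E=\Spec E\times_KA$ is \emph{twisted affine} if it is $\sigma\times\tau$ followed by a translation, where $\sigma\in\Aut(E/K)$ and $\tau$ is an isogeny of $A$.

\begin{lemma}\label{coset}
Let $\Sigma$ be a monoid of twisted affine maps preserving a closed subvariety $Z\subset A_E$. If $Z$ is not a coset, then some element of $E(Z)\setminus E$ is fixed by $\Sigma$.
\end{lemma}

\begin{proof}
Each element of $\Sigma$ maps $Z$ onto $Z$, so its linear part $\tau$ preserves the identity component of the stabilizer of $Z$. Dividing by this group, we may assume that $Z$ has finite stabilizer and positive dimension.

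Fix $n>\dim A+e$ and let $\Delta\subset A^n$ be the diagonal. Let $V\subset A^n$ be the smallest closed subvariety over $K$ such that $V_E\supset Z^n+\Delta_E$. Then
$$\dim V\le n\dim Z+\dim A+e<n(\dim Z+1).$$
We claim that the identity component $N$ of the stabilizer of $V$ equals $\Delta$. It contains $\Delta$ and is stable under permutations of the coordinates. If $N\ne\Delta$, then $H=\{a_1-a_2:a\in N\}$ is a nonzero connected group. Subtracting from $a\in N$ its image under a transposition shows that $N$ contains $(h,-h,0,\dots,0)$ for every $h\in H$. These points, their permutations and $\Delta$ generate a group containing $H^n$. Hence $V_E\supset(Z+H)^n$, whose dimension is at least $n(\dim Z+1)$. This contradiction proves the claim.

The linear parts $\tau$, acting diagonally, induce dominant self-morphisms of $V/\Delta$. By Fact~\ref{ueno} there are finitely many of these. Hence the $\tau$ have finitely many restrictions to $Z-Z$, and so to the semiabelian variety $A'$ which $Z-Z$ generates.

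Consider the Gauss map, which sends a smooth point of $Z$ to its tangent space, viewed in a Grassmannian of $\Lie A'$. An element of $\Sigma$ transforms it by $d\tau$. Its affine coordinates therefore have finite $\Sigma$-orbits in $E(Z)$. They do not all lie in $E$, for otherwise a nonzero translation-invariant vector field would be tangent to $Z$, and the stabilizer would be infinite. Take a coordinate outside $E$. The elementary symmetric functions of its orbit are fixed by $\Sigma$, and one of them lies outside $E$.
\end{proof}

\begin{lemma}\label{skew}
Let $\Phi(b,a)=(\psi(b),\tau(a)+h(b))$, where $(B,\psi)$ is a system, $\tau$ is an isogeny of $A$, and $h\colon B\dra A$. Let $Z\subset B\times A$ be a $\Phi$-stable closed subvariety which dominates $B$ and has no invariants. Then $Z$ is stable under translation by a semiabelian subvariety $H\subset A$, preserved by a power of $\tau$, such that $Z/H\subset B\times A/H$ is a cover of $B$.
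\end{lemma}

\begin{proof}
Extend $\psi^*$ to an automorphism of $E=\overline{K(B)}$. Then $\Phi$ induces a twisted affine map of $A_E$ preserving the geometric generic fibre of $Z$. Some component of this fibre is periodic. By Fact~\ref{noinv} and Lemma~\ref{coset}, it is a coset of a subgroup $H$, which is defined over $K$. The other components are its Galois conjugates, so they are cosets of $H$ as well.
\end{proof}

\subsection{Linear extensions}
The following lemma is a variant, for monoids and for subvarieties, of the theorem of Ghioca and Xie \cite{GX}.

Let a monoid $S$ act on a smooth variety $B$ by dominant rational maps. Suppose we are given dense open sets $B_s\subset B$ on which $s$ is an \'etale morphism to $B$, with $B_t\cap t^{-1}(B_s)\subset B_{st}$. Suppose also that $S$ acts on $B\times\bA^r$ by
$$s(b,y)=(s(b),C_s(b)y),\qquad C_s\in\GL_r(\OO(B_s)).$$

\begin{lemma}\label{linear}
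Let $Y\subset B\times\bA^r$ be a stable closed subvariety which dominates $B$ and has no invariants. Then there is a proper closed subset $W\subset Y$ with the following property. If $(b,y)\in(Y\setminus W)(K)$ and $\{s(b):b\in B_s\}$ is dense in $B$, then $\{s(b,y):b\in B_s\}$ is dense in $Y$.
\end{lemma}

\begin{proof}
Call a closed set \emph{horizontal} if all its components dominate $B$. Let $P\subset B\times B\times\GL_r$ be the closure of the set of all triples $(b,s(b),C_s(b))$. The constructible set
$$\{((b,y),(b',Cy)):(b,b',C)\in P\}\cap(Y\times Y)$$
is dense in $Y\times Y$ by Fact~\ref{graphs}. So it contains a dense open set $O$. Let $Y_0$ be the first projection of $O$.

Suppose a stable horizontal closed set $Z\subset Y$ meets $Y_0$. Choose a geometric generic point $(b,y)\in Y_0$ of a component of $Z$. As $b$ is generic in $B$, the fibre $P_b$ is the closure of the points $(s(b),C_s(b))$. Thus $(b',Cy)\in Z$ for all $(b',C)\in P_b$. So $Z$ contains the fibre of $O$ over $(b,y)$, and $Z=Y$. It follows that the closure $W$ of the union of all proper stable horizontal closed subsets of $Y$ is proper. It is itself stable and horizontal.

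Let $I\subset K(B)[y]$ be the ideal of the generic fibre of $W$. The map $s^*$ preserves $I$ and degrees, and it preserves linear independence over $K(B)$. Counting dimensions in bounded degree shows that $s^*I$ spans $I$. Since $s$ is flat on $B_s$, we get $s^{-1}(W)=W$ over $B_s$.

Now let $(b,y)$ be as in the statement. The points $s(b,y)$ avoid $W$. Their closure dominates $B$, and the union of its components which dominate $B$ is stable. This union is not contained in $W$, so it equals $Y$.
\end{proof}

\subsection{Invariant parallelisms}
The next proposition is the heart of the paper.

\begin{prop}\label{dichotomy}
Let $E\supset K$ be algebraically closed of finite transcendence degree over $\Q$. Let $F=E(V)$, where $V$ is a variety of dimension $d>0$ over $E$. Let $\Sigma$ be a monoid of $K$-endomorphisms of the field $F$, each mapping $E$ onto $E$. Assume that $\Sigma$ fixes each element of a basis $\omega_1,\dots,\omega_d$ of $\Omega_{F/E}$, and that $d\omega_k\in\sum_{i,j}K\,\omega_i\wedge\omega_j$ for all $k$. Then one of the following holds:
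\begin{enumerate}
\item[(i)] some finite-dimensional $\Sigma$-stable $E$-subspace of $F$ is not contained in $E$;
\item[(ii)] some nonzero $K$-linear combination of the $\omega_i$ is closed.
\end{enumerate}
\end{prop}

\begin{proof}
Assume that both fail. Embed $E$ in $\CC$, and replace $\Sigma$ by the monoid of all extensions of its elements to $\CC(V)$ which map $\CC$ onto $\CC$. A finite-dimensional subspace of $\CC(V)$ stable under $\Aut(\CC/E)$ is defined over $E$, so (i) still fails. We may thus take $E=\CC$. By linear algebra, no nonzero $\CC$-linear combination of the $\omega_i$ is closed.

Call a tensor in $\Omega_{F/\CC}^{\otimes m}$ \emph{constant} if its coefficients in the basis built from the $\omega_i$ lie in $\CC$. The coefficients of a finite-dimensional stable space of tensors span a finite-dimensional stable subspace of $F$. Therefore
\begin{equation}\label{constant}
\text{every finite-dimensional $\Sigma$-stable space of tensors consists of constant tensors.}
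\end{equation}

The vector fields $\xi_i$ dual to the $\omega_i$ span a Lie algebra over $K$. By Ado's theorem it has a faithful representation $\iota$ in some $\mathfrak{gl}_n(K)$. Put $\Theta=\sum_i\iota(\xi_i)\omega_i$. Then $\Theta\ne0$, it is fixed by $\Sigma$, and $d\Theta+\Theta\wedge\Theta=0$. So $\nabla=d+\Theta$ is a flat connection. Shrink $V$ so that it is smooth and affine, has \'etale coordinates $t_1,\dots,t_d$, and the $\omega_i$ form a regular basis of $\Omega^1_V$. Fix a smooth projective compactification $\overline V$ with simple normal crossing boundary $D$.

\begin{claim}\label{regular}
The connection $\nabla$ has regular singularities.
\end{claim}

\begin{proof}[Proof of Claim~\ref{regular}]
There is a constant $c$ such that each operator $\nabla_{\partial/\partial t_i}$ raises pole orders along $D$ by at most $c$, and this persists after reduction at a general $u$. There $(\partial/\partial t_i)^p=0$, so $\Psi(\partial/\partial t_i)$ has poles of order at most $cp$. Let $\cV$ be the finite-dimensional space of polynomials of degree at most $n$ in $T,dt_1,\dots,dt_d$ with coefficients in $H^0(\overline V,ncD)$. Extracting $p$-th roots, we see that $\chi_u$ lies in the reduction of $\cV$ for general $u$.

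Let $s\in\Sigma$ induce $\sigma$ on $\CC$. Then $s$ is the twist by $\sigma$ followed by pullback along a dominant rational map $f\colon V\dra V^\sigma$ over $\CC$. We have $f^*\nabla^\sigma=\nabla$ and $f^*\cV^\sigma=s(\cV)$. Enlarge $R$ so that these objects are defined over it. Applying the previous paragraph to $\nabla^\sigma$ and pulling back, we find that $\chi_u$ lies in the reduction of $s(\cV)$ for general $u$.

The intersection $\cV_\infty=\bigcap_{s\in\Sigma}s(\cV)$ is attained by finitely many $s$. So $\chi_u$ lies in the reduction of $\cV_\infty$ for general $u$. For $t\in\Sigma$ we have $t(\cV_\infty)\supset\cV_\infty$, and equality holds by dimension. By \eqref{constant}, $\chi_u$ is a polynomial in $T$ and the $\omega_i$ with coefficients in the residue field $k(u)$. Its roots $\eta_j$ are then $\overline{k(u)}$-linear combinations of the $\omega_i$, and they are closed by Fact~\ref{connections}(a). But $d$ is injective on the span of the $\omega_i$, and it remains so for general $u$. Hence $\chi_u=T^n$, and Fact~\ref{connections}(b) applies.
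\end{proof}

Let $F'$ be a finite extension of $F$. Call $\theta\in\Omega_{F'/\CC}^{\otimes m}$ \emph{admissible} if the following holds for every prime divisor $Q$ on every smooth model of every finite extension of $F'$: at the generic point of $Q$, the tensor $\theta$ is a section of $\Omega^1(\log Q)^{\otimes m}$, and it is regular there if $\nabla$ is nonsingular along $Q$.

Let $\Gamma\subset\GL_n(\CC)$ be the monodromy group of $\nabla$.

\begin{claim}\label{admissible}
Let $V'\to V$ be the finite \'etale covering attached to a normal subgroup of finite index in $\Gamma$. Then every admissible tensor on $V'$ is constant.
\end{claim}

\begin{proof}[Proof of Claim~\ref{admissible}]
The admissible tensors of order $m$ on $V$ form a subspace of the finite-dimensional space $H^0(\overline V,\Omega^1(\log D)^{\otimes m})$. This subspace is stable under each $s\in\Sigma$, because the definition is algebraic, $s$ fixes $\nabla$, and a finite extension of $F$ is also a finite extension of $s(F)$. So \eqref{constant} proves the claim for $V'=V$.

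In general, let $\theta$ be admissible on $V'$, and form $\prod_\gamma(T-\gamma\theta)$ in the symmetric algebra on $\Omega^{\otimes m}$, where $\gamma$ runs through $\Gal(V'/V)$. Its coefficients are tensors on $V$ which are admissible on $V'$. They are also admissible on $V$. Indeed, being logarithmic can be checked after a finite extension; and if $\nabla$ is nonsingular along $Q$, then the pullback of $V'\to V$ is unramified over $Q$, so regularity descends. These coefficients are therefore constant. Hence the coefficients of $\theta$ are algebraic over $\CC$, and $\theta$ is constant.
\end{proof}

We now reach a contradiction in each of three cases.

\smallskip
\emph{Case 1: $\Gamma$ is not virtually solvable.} Let $N$ be the quotient of the identity component of the Zariski closure of $\Gamma$ by its radical. By Selberg's lemma, there is a covering $V'$ as in Claim~\ref{admissible} for which the induced representation $\rho\colon\pi_1(V')\to N$ is Zariski dense with torsion-free image. By Fact~\ref{CDY}(a), $\rho$ comes from a big representation on some $Y$, and $\dim Y>0$. Let $\overline Y$ be a smooth projective compactification with simple normal crossing boundary. Let $D'$ be the union of those boundary components around which $\rho$ is nontrivial.

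We can arrange the following, by a device which also appears in \cite{Bru}: \emph{if a small analytic disc in $\overline Y$ meets the boundary only at its centre, and the centre lies on $D'$, then $\rho$ is nontrivial on the punctured disc.} To see this, note that the local monodromies $\gamma_1,\dots,\gamma_k$ along a boundary stratum commute, and that a disc with contact orders $a\in\Z_{>0}^k$ has monodromy $\prod\gamma_i^{a_i}$. Let $L\subset\Z^k$ be the kernel of $a\mapsto\prod\gamma_i^{a_i}$. By blowing up strata, subdivide the cones $\mathbb R_{\ge0}^k$ so that each set $L_{\mathbb R}\cap\mathbb R_{\ge0}^k$ is a union of cones. On the new model, suppose a disc has trivial monodromy. Its contact vector is interior to the cone of its stratum, so that whole cone lies in $L_{\mathbb R}$. All boundary components through the centre then have monodromy of finite order, hence trivial monodromy, as required.

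The representation extends to $\overline Y\setminus D'$ and remains big. By Fact~\ref{CDY}(b), some multiple of $K_{\overline Y}+D'$ has two linearly independent sections. View them as tensors and pull them back to $V'$. They are admissible: pullbacks of logarithmic tensors are logarithmic, and a divisor $Q$ with trivial monodromy has its generic point mapped outside $D'$, by the property just arranged. By Claim~\ref{admissible} both are constant. This is absurd, since one is a nonconstant function times the other.

\smallskip
\emph{Case 2: $\Gamma$ is infinite and virtually solvable.} As $\Gamma$ is finitely generated, some normal subgroup of finite index maps onto $\Z$. This gives a covering $V'$ and a nonzero class $\kappa\in H^1(V',\Z)$ which vanishes on loops with trivial monodromy. If a smooth compactification of $V'$ has a nonzero regular $1$-form, then that form is closed and admissible. Otherwise $\kappa$ is represented by a closed logarithmic $1$-form \cite[Section~3.2]{De2}. Its residue vanishes along every $Q$ with trivial monodromy, so it is admissible. Either way, Claim~\ref{admissible} produces a nonzero closed $\CC$-linear combination of the $\omega_i$, which we have excluded.

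\smallskip
\emph{Case 3: $\Gamma$ is finite.} By Fact~\ref{connections}(c), $\nabla$ has a basis of horizontal vectors in $\overline F^{\,n}$. Their entries span a finite-dimensional $\CC$-subspace $W\subset\overline F$. It is stable under every extension to $\overline F$ of an element of $\Sigma$, and in particular under $\Gal(\overline F/F)$. Let $W^k$ be the span of the products of $k$ elements of $W$. Each $W^k\cap F$ is finite-dimensional and $\Sigma$-stable, so it lies in $\CC$. These spaces contain the coefficients of the minimal polynomials over $F$ of the elements of $W$. Hence $W\subset\CC$, which forces $\Theta=0$. This last contradiction proves the proposition.
\end{proof}

\section{Proofs of our main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{lifting}]
Let $(X,\varphi)$ be a rigid extension of $(B,\psi)$ with no invariants. Then $B$ has no invariants, so it is good. We must show that $X$ is good.

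\begin{lemma}\label{reduction}
We may assume that $X\dra B$ is parallelized.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{reduction}]
Among the extensions $(P,\Phi)$ of iterates of $(X,\varphi)$ which are parallelized over $B$, choose one of least dimension. It suffices to show that $P$ has no invariants, since $X$ is good if $P$ is.

Suppose $f\in K(P)\setminus K$ is invariant. By Fact~\ref{noinv}, $f$ is transcendental over $K(X)$. Shrink $P$ so that the map $P\to X\times\bA^1$ given by $f$ is smooth, and so that finitely many invariant forms are regular and generate $\Omega^1_{P/B}$. For general $c\in K$, every component of $\{f=c\}$ meets the open set on which $\Phi$ is an \'etale morphism to $P$. So $\Phi$ maps each component dominantly to a component, and one of them is periodic. It dominates $X$, and the restrictions of the invariant forms parallelize it over $B$. This contradicts the choice of $P$.
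\end{proof}

The property of being parallelized survives passing to a cover of $X$, and replacing $B$ by a larger factor.

A rational map from a system to a semiabelian variety will be called \emph{equivariant} if it intertwines the given map with a dominant regular self-map. For a cover of $X$, the closure of the image of such a map is a coset, by Lemma~\ref{coset} with $E=K$. Replacing $X$ by a cover, choose a dominant equivariant map $\alpha\colon X\dra A$ with $\dim A$ maximal among all covers. If $\beta$ is another equivariant map, then considering $(\alpha,\beta)$ shows that
\begin{equation}\label{maximal}
\begin{gathered}
\text{every equivariant map from a cover of $X$ to a semiabelian variety}\\
\text{has coordinates algebraic over }K(A).
\end{gathered}
\end{equation}

\begin{lemma}\label{join}
The closure $Y$ of the image of $X$ in $B\times A$ is good.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{join}]
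By Facts~\ref{adelic} and~\ref{JSXZ}, for almost all $(b,a)\in Y$ both $b$ and $a$ have dense orbits, and the orbit of $(b,a)$ under a suitable iterate has irreducible closure $Z$. Then $Z$ dominates $B$ and $A$, and has no invariants. Lemma~\ref{skew} provides $H\subset A$ such that $B'=Z/H$ is a cover of $B$. In particular $\dim Z=\dim B+\dim H$.

Take a cover $X'$ of $X$ which dominates $B'$. The dominant equivariant map $X'\dra B'\to A/H$ defines a subfield of $K(X')$ of transcendence degree $\dim A/H$. This subfield is algebraic over $K(B)$, and by \eqref{maximal} it is also algebraic over $K(A)$. Hence
$$\dim Y\le\dim B+\dim A-\dim A/H=\dim Z,$$
and so $Z=Y$.
\end{proof}

Among all good factors of covers of $X$ whose function field contains $K(B)K(A)$, choose one of largest dimension; one exists by Lemma~\ref{join}. Rename the cover $X$ and the factor $B$. Since covers of good systems are good, we may assume that $K(B)$ is algebraically closed in $K(X)$. It remains to prove that $\dim B=\dim X$, and we suppose otherwise.

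Let $E=\overline{K(B)}$, and let $F=K(X)\otimes_{K(B)}E$ be the function field of the geometric generic fibre. Let $\Sigma$ be the monoid of all endomorphisms $(\varphi^n)^*\otimes\sigma$ of $F$, where $n\ge0$ and $\sigma\in\Aut(E)$ extends $(\psi^n)^*$. It contains $\Gal(E/K(B))$.

\begin{lemma}\label{nolinear}
Every finite-dimensional $\Sigma$-stable $E$-subspace of $F$ lies in $E$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{nolinear}]
By Galois descent, such a space has a basis $y=(y_1,\dots,y_r)$ in $K(X)$. Then $\varphi^*y=Cy$ with $C\in\GL_r(K(B))$. We may take $B$ smooth. Choose a dense open $U\subset B$ on which $\psi$ is \'etale and $C$ is regular and invertible. Apply Lemma~\ref{linear} to the closure of the image of $X$ in $B\times\bA^r$, with
$$B_{\psi^n}=\{b:b,\psi(b),\dots,\psi^{n-1}(b)\in U\}.$$
By Fact~\ref{adelic} this image is good. The maximality of $\dim B$ gives $y_i\in E$ for all $i$.
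\end{proof}

\begin{lemma}\label{descent}
Let $J$ be a semiabelian variety over $K$, and let $M\subset J(F)/J(E)$ be a finitely generated $\Sigma$-stable subgroup. After a base change by a cover of $B$, there is $k\ge1$ such that every element of $kM$ is represented by a rational map $X\dra J$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{descent}]
The group $\Gal(E/K(B))$ acts on $M$ with kernel $\Gal(E/L)$, where $L$ is finite over $K(B)$. Fix $s=\varphi^*\otimes\sigma\in\Sigma$; it is injective on $M$. For $\gamma\in\Gal(E/L)$, the element $\gamma'=\sigma^{-1}\gamma\sigma$ lies in $\Gal(E/K(B))$ and satisfies $s\gamma'=\gamma s$. So $\gamma'$ acts trivially on $M$, which means that $\gamma$ fixes $\sigma(L)$. Thus $\sigma(L)\subset L$, and $L$ defines a cover of $B$. Generators of $M$ have representatives defined over a finite Galois extension of $L$. Let $k$ be its degree, and take traces.
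\end{proof}

Such a base change affects neither $F$ nor the two maximality properties.

\begin{lemma}\label{noabelian}
A smooth projective model of $F/E$ has trivial Albanese variety.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{noabelian}]
Let $\mathcal A$ be the Albanese variety of a smooth projective model of $K(X)/K(B)$. The map $\varphi$ induces an isogeny $\mathcal A\to\psi^*\mathcal A$. Spread out $\mathcal A$, a polarization and this isogeny over a dense open subset of $B$. As $B$ is good, this subset contains a dense orbit. The fibres of $\mathcal A$ along the orbit are isogenous over a single finitely generated field. By Fact~\ref{faltings}, the moduli map of $\mathcal A$ takes finitely many values on a dense set, so it is constant. Hence $\mathcal A_E\cong J_E$ for an abelian variety $J$ over $K$.

Suppose $J\ne0$. Then $M=J(F)/J(E)=\Hom(\mathcal A_E,J_E)$ is nonzero and free of finite rank. By Lemma~\ref{descent}, after a base change there is a rational map $X\dra J$ which is nonconstant on the generic fibre over $B$. It factors through the Albanese map of a smooth projective model of $X$. The latter map is equivariant, and $K(A)\subset K(B)$, so this contradicts \eqref{maximal}.
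\end{proof}

\begin{lemma}\label{notorus}
The group $F^*/E^*$ has no nontrivial finitely generated $\Sigma$-stable subgroup.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{notorus}]
Suppose it has one. The group $F^*/E^*$ is free abelian, since it embeds in a group of divisors. By Lemma~\ref{descent}, after a base change there are $u_1,\dots,u_r\in K(X)^*$, with $r\ge1$, which form a basis of a stable subgroup. The map $u\colon X\dra\bG_m^r$ then satisfies
$$u\circ\varphi=h\cdot\tau(u),\qquad h\in\bG_m^r(K(B)).$$
Here $\tau$ is an isogeny, because $\Sigma$ acts injectively on $F^*/E^*$.

Consider the system $(b,t)\mapsto(\psi(b),h(b)\tau(t))$ on $B\times\bG_m^r$. For almost all $x\in X(K)$, the orbit of $(\pi(x),u(x))$ under a suitable iterate has irreducible closure $Z$, which dominates $B$ and has no invariants. Lemma~\ref{skew} gives a subtorus $H$ such that $B'=Z/H$ is a cover of $B$. On a cover $X'$ of $X$ dominating $B'$ we have two maps to $\bG_m^r/H$: the class $\bar u$ of $u$, and the map $z$ coming from $B'$. They satisfy the same functional equation, so the factor coming from $h$ cancels in $\bar u/z$. Thus $\bar u/z$ is equivariant. By \eqref{maximal} it is algebraic over $K(B)$, and hence so is $\bar u$.

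Since the $u_i$ are independent modulo $E^*$, this forces $H=\bG_m^r$. Therefore $Z=B\times\bG_m^r$. So $B\times\bG_m^r$ is a good factor of $X$, contrary to the maximality of $\dim B$.
\end{proof}

We can now finish. Choose a basis $\omega_1,\dots,\omega_d$ of $\Omega_{K(X)/K(B)}$ consisting of invariant forms. The coefficients of $d\omega_k$ in the basis $\omega_i\wedge\omega_j$ are invariant functions, so they lie in $K$. By Proposition~\ref{dichotomy} and Lemma~\ref{nolinear}, there is a nonzero closed form $\eta\in\Omega_{F/E}$ fixed by $\Sigma$.

By Lemma~\ref{noabelian}, the first de Rham cohomology group of any smooth affine model of $F/E$ is spanned by logarithmic derivatives of units. Hence
$$\eta=dv+\sum_ic_i\frac{du_i}{u_i},\qquad v\in F,\quad u_i\in F^*,\quad c_i\in E.$$
The residues of $\eta$ determine the element $\sum c_i\otimes u_i$ of $E\otimes_\Z(F^*/E^*)$. So $\Sigma$ fixes both this element and $dv$.

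It follows that $E+Ev$ is stable, and Lemma~\ref{nolinear} gives $dv=0$. Let $M$ be the smallest saturated subgroup of $F^*/E^*$ such that $\sum c_i\otimes u_i\in E\otimes M$. It is finitely generated. For $s\in\Sigma$, the saturation of $s(M)$ contains $M$ and has the same rank, so $s(M)\subset M$. By Lemma~\ref{notorus}, $M$ is trivial. Thus $\eta=0$, a contradiction. Hence $\dim B=\dim X$, and $X$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume that $X$ has no invariants. The tower, and the extensions and forms which witness its rigidity, are defined over an algebraically closed subfield $K_0\subset K$ of finite transcendence degree over $\Q$. There are no invariants over $K_0$ either. Applying Theorem~\ref{lifting} to each step, we obtain a $K_0$-point with dense orbit. Its orbit remains dense over $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{monoid}]
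Assume that $S$ has no invariants. We first treat the case where $G=A$ is semiabelian.

Write $s(x)=\tau_s(x)+y_s$. The connected groups $(\tau_s^{k!}-1)A$ decrease with $k$; let $N_s$ be their eventual value. Choose $s_1,\dots,s_m\in S$ such that $\sum_iN_{s_i}$ contains every $N_s$. Let $x$ be the point given by Fact~\ref{free} for $y_{s_1},\dots,y_{s_m}$, and suppose that $\OO_S(x)$ is not dense.

Choose $x'\in\OO_S(x)$ whose orbit closure $Z$ is minimal. Then every point of $\OO_S(x')$ has its orbit dense in $Z$. The elements of $S$ are finite maps, so they send components of $Z$ of top dimension onto such components. It follows that the components $Z_0,\dots,Z_l$ of $Z$ all have the same dimension, and that each can be mapped onto any other. Choose $t_j\in S$ with $t_j(Z_j)=Z_0$, and let $S_0$ be the stabilizer of $Z_0$. Then
\begin{equation}\label{index}
\text{for every $s\in S$ there is $j$ such that $t_js\in S_0$.}
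\end{equation}

We claim that $Z_0$ is a coset. If not, Lemma~\ref{coset} gives a nonconstant $S_0$-invariant function on $Z_0$. The fibres over $\bP^1$ of the closure of its graph cover $Z_0$ by proper closed $S_0$-stable subsets. One of them, say $Z'$, contains a point of $\OO_S(x')$. By \eqref{index}, the orbit of that point lies in $\bigcup_jt_j^{-1}(Z')$, which has smaller dimension than $Z$. This proves the claim. So $Z_0$ is a coset of a proper connected subgroup $H$.

Each element of $S$ acts bijectively on $A(K)/A_{\rm tor}$, and therefore permutes the finitely many sets $Z_j+A_{\rm tor}$. Since $x'$ lies in one of them, so does $x$. The component $Z_0$ was arbitrary, so we may assume $x\in Z_0+A_{\rm tor}$. For each $i$ there is then $k\geq1$ with $s_i^k(x)-x\in H+A_{\rm tor}$. Fact~\ref{free}, applied to the sum of $H$ and a finite group, gives $(\tau_{s_i}^k-1)A\subset H$. Hence $H$ contains every $N_s$.

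Thus $S_0$ acts on $A/H$ with a fixed point, and with linear parts of finite order. These linear parts form a torsion subgroup of $\End(A/H)^\times$, which embeds in some $\GL_r(\Z)$; so they form a finite group. Therefore $S_0$ fixes a nonconstant $f\in K(A)$. By \eqref{index}, the graph of every $s\in S$ lies in one of the finitely many hypersurfaces $f(t_j(a'))=f(a)$ of $A\times A$. This contradicts Fact~\ref{graphs}, and proves the semiabelian case.

For general $G$, let $N$ be the subgroup generated by the unipotent elements of the largest connected affine subgroup of $G$. It is closed, connected and normal, and $A=G/N$ is semiabelian. A surjective endomorphism of $G$ restricts to an isogeny of $N$, which is an automorphism because $N$ has finite fundamental group. So $S$ acts on $A$, and some $a\in A(K)$ has a dense orbit. More precisely, such points are Zariski dense in $A$, because the property in Fact~\ref{free} is unchanged when a torsion point is added to $x$.

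The Levi factors of $N$ are semisimple, so $\Aut(N)$ is an algebraic group acting algebraically on $N$ \cite{HM}. Hence the algebra $K[N]$ is generated by a finite-dimensional subspace $W_0$ which is stable under left translations and under automorphisms. The functions $f$ on $G$, defined locally over $A$, for which $n\mapsto f(gn)$ lies in $W_0$ for every $g$, form a vector bundle $\mathcal W$ on $A$. The group $G$ embeds as a closed subvariety of the dual bundle, and each $s\in S$ induces an isomorphism $s^*\mathcal W\to\mathcal W$.

Trivialize $\mathcal W$ over a dense open $B\subset A$, and apply Lemma~\ref{linear} with $B_s=B\cap s^{-1}(B)$. We obtain a dense open subset of $G$ in which every point lying over a point of $A$ with dense orbit has a dense orbit. By the density noted above, such a point exists.
\end{proof}

\begin{remark}
We do not prove Conjecture~\ref{conj} in general. The invariant forms are what produce the flat connection in Proposition~\ref{dichotomy}, and we have no replacement for them when an extension is not rigid. Nor do we prove Theorem~\ref{main} for monoids. Our proof uses Fact~\ref{adelic} to keep a whole orbit away from the poles of the matrices $C$ and the maps $h$, and that fact concerns a single map. In Theorem~\ref{monoid} no such poles occur.
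\end{remark}

\begin{thebibliography}{LPRT}

\bibitem[AC]{AC} E.~Amerik and F.~Campana, \emph{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial}, Pure Appl. Math. Q. \textbf{4} (2008).

\bibitem[BGR]{BGR} J.~Bell, D.~Ghioca and Z.~Reichstein, \emph{On a dynamical version of a theorem of Rosenlicht}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017).

\bibitem[Bit]{Bit} T.~Bitoun, \emph{On the $p$-supports of a holonomic $\mathcal D$-module}, Invent. Math. \textbf{215} (2019).

\bibitem[BC]{BC} D.~Bl\'azquez-Sanz and G.~Casale, \emph{Parallelisms \& Lie connections}, SIGMA \textbf{13} (2017).

\bibitem[Bru]{Bru} Y.~Brunebarbe, \emph{Existence of the Shafarevich morphism for semisimple local systems on quasi-projective varieties}, arXiv:2305.09741.

\bibitem[CDY]{CDY} B.~Cadorel, Y.~Deng and K.~Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

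\bibitem[Cas]{Cas} G.~Casale, \emph{Enveloppe galoisienne d'une application rationnelle de $\bP^1$}, Publ. Mat. \textbf{50} (2006).

\bibitem[De1]{De1} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[De2]{De2} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[FW]{FW} G.~Faltings, G.~W\"ustholz et al., \emph{Rational points}, Aspects of Math. E6, Vieweg, 1984.

\bibitem[GH]{GH} D.~Ghioca and F.~Hu, \emph{Density of orbits of endomorphisms of commutative linear algebraic groups}, New York J. Math. \textbf{24} (2018).

\bibitem[GSa]{GSa} D.~Ghioca and M.~Satriano, \emph{Density of orbits of dominant regular self-maps of semiabelian varieties}, Trans. Amer. Math. Soc. \textbf{371} (2019); numbering as in arXiv:1708.06221.

\bibitem[GSc]{GSc} D.~Ghioca and T.~Scanlon, \emph{Density of orbits of endomorphisms of abelian varieties}, Trans. Amer. Math. Soc. \textbf{369} (2017).

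\bibitem[GX]{GX} D.~Ghioca and J.~Xie, \emph{Algebraic dynamics of skew-linear self-maps}, Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem[HM]{HM} G.~Hochschild and G.~D.~Mostow, \emph{Automorphisms of affine algebraic groups}, J. Algebra \textbf{13} (1969).

\bibitem[Iit]{Iit} S.~Iitaka, \emph{Algebraic geometry}, Grad. Texts in Math. 76, Springer, 1982.

\bibitem[JSXZ]{JSXZ} J.~Jia, T.~Shibata, J.~Xie and D.-Q.~Zhang, \emph{Endomorphisms of quasi-projective varieties: towards Zariski dense orbit and Kawaguchi--Silverman conjectures}, arXiv:2104.05339.

\bibitem[JXZ]{JXZ} J.~Jia, J.~Xie and D.-Q.~Zhang, \emph{Surjective endomorphisms of projective surfaces: the existence of infinitely many dense orbits}, arXiv:2005.03628.

\bibitem[KM]{KM} M.~Kamensky and R.~Moosa, \emph{Binding groups for algebraic dynamics}, preprint, 2024.

\bibitem[Katz]{Katz} N.~Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES \textbf{39} (1970).

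\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993).

\bibitem[LPRT]{LPRT} F.~Lo Bianco, J.~V.~Pereira, E.~Rousseau and F.~Touzet, \emph{Rational endomorphisms of codimension one holomorphic foliations}, J. Reine Angew. Math. \textbf{789} (2022).

\bibitem[MS]{MS} A.~Medvedev and T.~Scanlon, \emph{Invariant varieties for polynomial dynamical systems}, Ann. of Math. \textbf{179} (2014).

\bibitem[NW]{NW} J.~Noguchi and J.~Winkelmann, \emph{Nevanlinna theory in several complex variables and Diophantine approximation}, Grundlehren Math. Wiss. 350, Springer, 2014.

\bibitem[PR]{PR} R.~Pink and D.~Roessler, \emph{On $\psi$-invariant subvarieties of semiabelian varieties and the Manin--Mumford conjecture}, J. Algebraic Geom. \textbf{13} (2004).

\bibitem[Xie]{Xie} J.~Xie, \emph{The existence of Zariski dense orbits for endomorphisms of projective surfaces} (with an appendix in collaboration with T.~Tucker), J. Amer. Math. Soc. \textbf{38} (2025); arXiv:1905.07021.

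\bibitem[Zh]{Zh} S.-W.~Zhang, \emph{Distributions in algebraic dynamics}, Surv. Differ. Geom. \textbf{10}, Int. Press, 2006.

\end{thebibliography}

\end{document}
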